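\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{framed}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

\title{\textbf{Potent Hash Families and their applications}:\\
Deterministic Interactive Coding with Optimal Resilience\\ in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the simulation of a two-party protocol of length $T$ over a noisy
channel. Gelles and Sahai gave an efficient randomized simulation with constant
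slowdown for random errors. Later work reached the largest tolerable fraction of
adversarial errors in near-linear time, again using randomness. The explicit tree
codes found this year remove the randomness, but yield only a small constant
tolerance. We show that determinism, speed and optimal tolerance can be had together.
\begin{itemize}
\item We define \emph{potent hash families} and construct them explicitly. For every
small tree of strings, almost every member of such a family detects all the nonzero
strings of the tree.
\item We use them to simulate any protocol up to a list of constant size, assuming only
that an arbitrarily small constant fraction of the rounds is free of errors.
\item We obtain a \emph{deterministic} simulation with $O(T)$ communication and
worst-case time $T\log^{O(1)}T$. It tolerates a $\frac16-\eps$ fraction of adversarial
errors over the binary alphabet, and a $\frac14-\eps$ fraction over every alphabet with at
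least four symbols. Both fractions are optimal.
\end{itemize}
Over the ternary alphabet the simulation tolerates $\frac29-\eps$, which we do not know to
be optimal. Over any binary symmetric channel of positive capacity it fails with
probability $2^{-\Omega(T)}$.
\end{abstract}

\section{Introduction}

Two parties wish to hold a $T$-bit conversation over a channel that corrupts some of
what they send. Each bit may depend on the one just received, so they cannot wait for
a long message to accumulate and then protect it with a block code.
Schulman~\cite{Sch92,Sch96} proved that a constant slowdown nevertheless suffices. His
deterministic simulation rests on tree codes, whose existence he showed
non-constructively. Gelles and Sahai~\cite{GS11} (see also~\cite{GMS11}) found that a
weaker object, a \emph{potent} tree code, is enough, and that one can be sampled with
$O(T)$ random bits. Their main theorem is a randomized simulation over the binary
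symmetric channel (BSC), with constant slowdown and failure probability
$2^{-\Omega(T)}$, that is efficient in expectation.

This theorem has since been improved in two directions. The first is resilience to
adversarial errors. No simulation with a fixed length and speaking order tolerates an
error fraction of $\frac14$~\cite{BR11}, or of $\frac16$ over the binary
alphabet~\cite{EGH16}. Braverman and Rao~\cite{BR11} reached $\frac14-\eps$ in exponential time.
Ghaffari and Haeupler~\cite{GH14} reached it in near-linear time, and Gupta and
Zhang~\cite{GZ22,GZ23} reached $\frac16-\eps$ over the binary alphabet in near-linear
time. Both near-linear simulations are randomized, and the deterministic versions
in~\cite{GH14} are non-uniform.

The second direction is determinism. Dittmer and Ostrovsky~\cite{DO26} and
Wang~\cite{Wan26} recently constructed explicit tree codes of constant rate and
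distance. Wang also decodes a prefix in near-linear time, provided that every suffix
has error fraction at most $1/6144$. Inserted into the simulations of
Schulman~\cite{Sch96} or of Brakerski, Kalai and Saxena~\cite{BKS20}, such codes give
deterministic polynomial-time simulations with constant slowdown against a small
constant fraction of errors. To our knowledge, no uniform deterministic polynomial-time
simulation with constant slowdown was known to approach either $\frac14$ or $\frac16$.

We give one that approaches both, and it runs in near-linear time. Put
\[
\rho_2=\tfrac16,\qquad \rho_3=\tfrac29,\qquad \rho_q=\tfrac14\quad(q\ge4).
\]
Our main result (Theorem~\ref{thm:main}) is that, over an alphabet of any fixed size $q$,
every $T$-bit protocol has a deterministic simulation that sends $O(T)$ symbols,
takes time $T\log^{O(1)}T$, and tolerates a $\rho_q-\eps$ fraction of adversarial errors. The
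proof has three parts.
\begin{itemize}\addtolength{\itemsep}{-0.4em}
\item We construct an explicit potent hash family (Theorem~\ref{thm:hash}).
\item We give a deterministic near-linear time simulation that outputs a short list
containing the correct transcript whenever an $\eps$ fraction of its rounds is clean
(Theorem~\ref{thm:list}).
\item We select the correct member of the list by a weighted vote, whose weights come
from a deterministic protocol of constant size (Lemma~\ref{lem:exchange}).
\end{itemize}
The main theorem of~\cite{GS11} follows, with no randomness and with a worst-case time
bound (Corollary~\ref{cor:bsc}). The earlier constructions we know of that approach
$\frac14$ use an alphabet that grows as $\eps\to0$. Here four symbols suffice.

The resilience is optimal for every $q\neq3$. For $q=3$ the gap between $\frac29$ and
$\frac14$ remains open. Our constant slowdown is very large, and we make no claim about
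the optimal rate.

\paragraph{Our approach.}
Near the optimal error fraction, the adversary may control all but a few rounds. Bob
therefore keeps several guesses for Alice's history, which we picture as pebbles on the
tree of all histories. In each round he tests the guesses against hash values sent by
Alice, and moves each pebble by at most one step. We use a rule under which a corrupted
round raises a certain potential by at most $1$, while a clean round that has not yet
found the history lowers it by the number of pebbles. With enough pebbles, a few clean
rounds outweigh all the others.

The adversary knows the hash functions and can steer the pebbles towards collisions.
However, in $N$ rounds the pebbles visit only a tree with about $N$ vertices. So we need
hash functions of which few err anywhere on any one such tree. As in a potent tree code,
errors are allowed and only their total number is bounded. The distance property of a
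tree code concerns a single pair of paths, whereas we need a bound for a branching set
of strings.

To build the hash, we cover a string by windows whose lengths grow geometrically with
their distance from its end. We evaluate a polynomial for each window, multiply the
value of the $k$th window by $Y^{\lambda k}$, and add. The leading coefficient in $Y$ comes from one
window unless two windows tie. Using many slopes $\lambda$ at once makes ties rare. Keeping
the slopes within a factor of two ensures that the windows that ever lead have small total
length.

\paragraph{Other Related Work.}
Shifting the contribution of each dyadic scale and examining an extreme coefficient is
the idea behind the tree codes of~\cite{DO26,Wan26}, with a precursor in the work of
Yankovitz~\cite{Yan25} on the construction of~\cite{CHS18}. The varying slope and the bound over
arbitrary subtrees are what we add. Tree codes were used as deterministic hash functions
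in~\cite{BKS20}. Our pebble rule is the double coverage rule of Chrobak and
Larmore~\cite{CL91}, used here to find frequent requests in the spirit of Misra and
Gries~\cite{MG82}. The random code of Appendix~\ref{app:random} is a form of the list tree
codes of Braverman and Efremenko~\cite{BE14}. Recursion on polylogarithmic blocks and the
passage from lists to a unique output follow~\cite{BK12,GH14}.

The weighted vote, and the question-and-answer protocol behind
Lemma~\ref{lem:exchange}, are due to Gupta and Zhang~\cite{GZ22,GZ23}, whose protocol is
randomized and binary. We make it deterministic and extend it to every alphabet. For the
separate problem of rates close to $1$ at low noise, see~\cite{Hae14,GHKRW16}.

\section{Preliminaries}\label{sec:pre}

Logarithms are in base $2$. Implied constants may depend on $\eps$ and $q$, and
$\tO(T)$ means $T\log^{O(1)}T$.

The protocol $\pi$ to be simulated is deterministic and has $T$ bits, which Alice and Bob
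send alternately. Any protocol can be put in alternating form by doubling its length, and
can be lengthened by appending zeros. A string is \emph{consistent} with a party if each
of that party's bits in it is what the party would send after the preceding bits. The
strings consistent with both parties are exactly the prefixes of the transcript, which we
denote by $\gamma$.

We work on a RAM with oracle access to $\pi$. A party starts with a handle to the empty
string. Given a handle to a string, it may at unit cost obtain a handle to a one-bit
extension, or ask for its own next bit. Running times are worst-case totals over the
whole execution and include all preprocessing.

\begin{definition}
A \textbf{simulation} of $\pi$ over an alphabet of size $q$ is a protocol over that
alphabet with fixed length and speaking order. It \textbf{tolerates} a fraction $\rho$ of
errors if, for all inputs, both parties output $\gamma$ whenever at most a $\rho$ fraction
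of all transmitted symbols is altered.
\end{definition}

We use two standard tools. First, $\F_{2^\ell}$ can be constructed deterministically in
time $\poly(\ell)$~\cite{Sho90}, and a polynomial of degree less than $D$ can be evaluated
at $D$ points with $D\log^{O(1)}D$ field operations~\cite[Chapter~10]{GG13}. The second is
a block code of large distance.

\begin{lemma}\label{lem:code}
For every $\xi>0$ there is a finite alphabet $\Gamma$ such that, for $T\le N=O(T)$, there
is a map $C:\{0,1\}^T\to\Gamma^N$, computable deterministically in time $\tO(T)$, whose
values on any two distinct inputs agree in at most $\xi N$ positions.
\end{lemma}
\begin{proof}
Concatenate two Reed--Solomon codes of small constant rate with a greedily chosen inner
code of length $O(\log\log T)$ over a large constant alphabet. This gives length $O(T)$
and relative distance at least $1-\xi/2$. Group symbols so that the length is at most
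$T$, and repeat the word cyclically up to length $N$. The repetition at most doubles the
fraction of agreements.
\end{proof}

\section{Potent Hash Families}\label{sec:potent}

\subsection{Potent Hash Families and Their Properties}

Let $\Sigma$ be a vector space over $\F_2$. A set of strings over $\Sigma$ is a
\emph{subtree} if it is closed under taking prefixes. A string is \emph{nonzero} if one of
its symbols is.

\begin{definition}
Let $h_1,\dots,h_N$ be maps on the strings of length at most $N$, each linear on the
strings of any given length. The map $h_t$ \textbf{fails} on a set $U$ if $h_t(d)=0$ for
some nonzero $d\in U$. The family is \textbf{$\delta$-potent} if, for every subtree $U$,
at most $\delta|U|$ of its members fail on $U$.
\end{definition}

The definition covers all subtrees. In an application, $U$ may therefore be determined
after the execution, by an adversary who knows the family.

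\begin{theorem}\label{thm:hash}
Let $r\ge2$, $\ell$ and $N$ be positive integers with $Nr\ell\le2^\ell$. The construction
below gives a $(124/r)$-potent family $h_1,\dots,h_N$ with symbols of $r\ell^4$ bits and
hash values of at most $4r^2\ell^4$ bits.
\end{theorem}

\subsection{Shifted Polynomials as Potent Hash Functions}

Let $\F=\F_{2^\ell}$, and let $\Sigma$ consist of the polynomials in $\F[X,Y]$ with
$\deg_X<\ell$ and $\deg_Y<r\ell^2$. We set $\deg_Y0=-\infty$. A \emph{scale} is an integer
$0\le k<\ell$, and a \emph{slope} is an integer $r\ell<\lambda\le2r\ell$. Fix distinct
points $\alpha_{t,\lambda}\in\F$, one for each $t\in[N]$ and each slope $\lambda$.

For a string $w$, put $w_i=0$ for $i\le0$ and define
\[
P_{k,w}(X,Y)=\sum_{0\le m<2^{k+1}}X^{\ell m}\,w_{|w|-m}(X,Y).
\]
The summands use disjoint sets of powers of $X$. Hence $\deg_YP_{k,w}$ is the largest
$Y$-degree among the last $2^{k+1}$ symbols of $w$. Also $\deg_XP_{k,w}<\ell2^{k+1}$.

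For a string $d$ of length $j$, let
\[
e_k(j)=2^k\bigl(\lfloor j/2^k\rfloor-1\bigr),\qquad\text{so that}\qquad
2^k\le j-e_k(j)<2^{k+1}.
\]
Let $d^{(k)}$ be the prefix of $d$ of length $\max(e_k(j),0)$. The hash value $h_t(d)$
consists of the last symbol $d_j$ and the polynomials
\begin{equation}\label{eq:hash}
h_{t,\lambda}(d)=\sum_{k=0}^{\ell-1}Y^{\lambda k}\,P_{k,d^{(k)}}(\alpha_{t,\lambda},Y),
\qquad r\ell<\lambda\le2r\ell .
\end{equation}
These $r\ell$ polynomials have degree less than $3r\ell^2$, so $h_t(d)$ has at most
$r\ell^4+3r^2\ell^4$ bits. Linearity is clear.

Write $a_k(d)=\deg_YP_{k,d^{(k)}}$. We first note that a symbol far from the end is seen
at a large scale.

\begin{lemma}\label{lem:cover}
If $m\ge0$ and $1\le i\le|d|-2^m$, then $a_k(d)\ge\deg_Yd_i$ for some scale $k\ge m-1$.
\end{lemma}
\begin{proof}
Let $j=|d|$. We have $e_0(j)=j-1\ge i$, and $e_{\ell-1}(j)\le0$ because $j<2^\ell$. Let $k$
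be the largest scale with $e_k(j)\ge i$. If $m\ge1$ then $e_{m-1}(j)>j-2^m\ge i$, so
$k\ge m-1$. Finally, $i>e_{k+1}(j)\ge e_k(j)-2^{k+1}$, so $d_i$ is among the last $2^{k+1}$
symbols of $d^{(k)}$.
\end{proof}

Fix a subtree $U$. Call a pair $(k,w)$ \emph{leading} if $P_{k,w}\ne0$ and there are
$d\in U$ and a slope $\lambda$ such that $w=d^{(k)}$ and $k$ maximizes
$a_k(d)+\lambda k$. We call $(d,\lambda)$ a \emph{witness} for the pair.

\begin{lemma}\label{lem:leading}
The sum of $2^k$ over all leading pairs $(k,w)$ is at most $31|U|$.
\end{lemma}
\begin{proof}
Since $w\in U$, scales $0$ and $1$ contribute at most $3|U|$. For each leading pair with
$k\ge2$, fix a witness $(d,\lambda)$. Then $|w|$ is a multiple of $2^k$ and
$|d|\ge|w|+2^k$. Let the pair charge the $2^{k-2}$ prefixes $u$ of $d$ with
\[
|w|+2^{k-2}\le|u|<|w|+2^{k-1}.
\]
The string $u$ and the scale $k$ determine $w$, so $u$ is charged at most once per scale.

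Suppose $u$ is charged by $(k,w)$ and $(k',w')$, where $k<k'$, with witnesses
$(d,\lambda)$ and $(d',\lambda')$. Let $a=\deg_YP_{k,w}$ and $a'=\deg_YP_{k',w'}$. These
are the degrees of a symbol of $w$ and a symbol of $w'$. Both symbols lie in $u$, and
hence in both $d$ and $d'$.

In $d$, the symbol of degree $a'$ is at distance at least $|u|-|w'|\ge2^{k'-2}$ from the
end. In $d'$, the symbol of degree $a$ is at distance at least $|d'|-|u|>2^{k'-1}$ from the
end. By Lemma~\ref{lem:cover} and the maximality of $k$ and $k'$,
\[
a+\lambda k\ge a'+\lambda(k'-3),\qquad a'+\lambda'k'\ge a+\lambda'(k'-2).
\]
Thus $\lambda(k'-k-3)\le a-a'\le2\lambda'<4\lambda$, and $k'-k\le6$. Each $u\in U$ is
therefore charged at most seven times, and the scales $k\ge2$ contribute at most $28|U|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hash}]
For each leading pair $(k,w)$, the leading coefficient of $P_{k,w}$ with respect to $Y$ is
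a nonzero polynomial in $X$ of degree less than $\ell2^{k+1}$. Let $Z\subseteq\F$ be the set
of roots of all these coefficients. By Lemma~\ref{lem:leading}, $|Z|\le62\ell|U|$.

Suppose $h_t(d)=0$ for a nonzero $d\in U$. The last symbol of $d$ is then zero, so
Lemma~\ref{lem:cover} shows that some $a_k(d)$ is finite. The function
$\lambda\mapsto\max_k(a_k(d)+\lambda k)$ is the upper envelope of at most $\ell$ lines
with distinct gradients, and has fewer than $\ell$ breakpoints. So the maximizing $k$ is unique
for at least $r\ell-\ell\ge r\ell/2$ slopes $\lambda$.

For such a slope, the coefficient of $Y^{a_k(d)+\lambda k}$ in~\eqref{eq:hash} is the
leading coefficient of $P_{k,d^{(k)}}$ evaluated at $\alpha_{t,\lambda}$. It vanishes, so
$\alpha_{t,\lambda}\in Z$. The points are distinct, and hence at most
$|Z|/(r\ell/2)\le124|U|/r$ members of the family fail on $U$.
\end{proof}

\section{Applications -- List Simulation with Few Clean Rounds}\label{sec:list}

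\subsection{Schemes with Clean Rounds}

We use two kinds of schemes, both deterministic. In an \emph{exchange scheme}, each
party sends one symbol per round, from an alphabet of constant size. A round is
\emph{clean} if both symbols arrive intact.

In a \emph{conversation scheme} of width $w$, the states of the parties at the start of a
round determine their strategies in an alternating $w$-bit protocol, the conversation of
that round. The adversary hands each party a $w$-bit string, and each party updates its
state from its string. The round is \emph{clean} if both strings equal the transcript of
the two strategies. We describe conversations with fields of fixed length, and make them
alternate by inserting dummy bits. Ill-formed fields are ignored.

\begin{definition}
A scheme of either kind with $N$ rounds is an \textbf{$\eps$-list scheme} for $\pi$ if
each party always outputs at most $L$ strings, where $L$ depends only on $\eps$, and both
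lists contain $\gamma$ whenever at least $\eps N$ rounds are clean.
\end{definition}

\begin{theorem}\label{thm:list}
For every $\eps\in(0,1)$ and every $T$-bit protocol there is an $\eps$-list exchange scheme
with $N$ rounds, $T\le N=O(T)$, that runs in time $\tO(T)$.
\end{theorem}

In particular, list decoding is possible up to an error fraction of $\frac12-\eps$, which
is optimal~\cite{GHS14}. We first analyze the pebble rule. We then use it twice: to let
Bob follow Alice's history, and to let Alice find the transcript. A recursion finally turns
conversations into exchanges.

\subsection{Moving Pebbles on a Tree}

Place $K$ pebbles and a \emph{target} on a rooted tree. A vertex may hold several
pebbles. Let $v$ be an unoccupied vertex that is either the root or the child of an occupied
vertex. A \emph{pull at $v$} makes the following moves simultaneously. One pebble moves from
the parent of $v$ to $v$, if $v$ is not the root. In addition, one pebble moves one step up from each occupied
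descendant of $v$ that has no other occupied vertex between itself and $v$. A pull at any
other kind of vertex is illegal, and is skipped.

The pull is \emph{aimed} if $v$ lies on the path from the root to the target, and no vertex
of this path from $v$ onwards is occupied.

\begin{lemma}\label{lem:pebbles}
Start with the pebbles and the target at the root. In any sequence of at most $N$ pulls
and at most $n$ moves of the target along an edge, at most $(N+K^2n)/K$ pulls are aimed.
\end{lemma}
\begin{proof}
Let $n_e$ be the number of pebbles that the edge $e$ separates from the target, and put
$\Phi=\sum_en_e(n_e+1)/2\ge0$. Initially $\Phi=0$. A move of the target changes one term, by
at most $K^2$.

In a pull at $v$, the moving pebbles cross distinct edges $e_1,e_2,\dots$ towards $v$.
Let $S_i$ be the side of $e_i$ that does not contain $v$, and let $k_i$ be the number of
pebbles in it. The sets $S_i$ are disjoint and contain all the pebbles, so
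$\sum_ik_i=K$. If the target is outside $S_i$, then $n_{e_i}$ drops from $k_i$ to $k_i-1$,
and its term changes by $-k_i$. If the target is in $S_i$, then $n_{e_i}$ rises from
$K-k_i$ to $K-k_i+1$, and its term changes by $K-k_i+1$.

Thus $\Phi$ changes by $-K$ if the target is in no $S_i$, and by $+1$ otherwise. An aimed
pull is of the first kind. If $A$ pulls are aimed, then $0\le N-KA+K^2n$.
\end{proof}

A pull creates at most one new vertex. We store the visited vertices in a trie, with the
children of each vertex in a balanced search tree, and keep the root path of each pebble
in an array. An ancestor test is then a single lookup. For constant $K$ and edge labels of
polylogarithmic length, a pull takes polylogarithmic time.

\subsection{Tracking a Growing Log}

Suppose Alice keeps a log, to which she appends an arbitrary $\beta$-bit entry after each
of $N$ rounds.

\begin{definition}
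An \textbf{$(H,\eps)$-tracker} is a conversation held at the start of each round, after
which Bob has $H$ candidates for the log. It \textbf{misses} a clean round if no candidate
equals the current log. We require that it miss at most $\eps N/2$ clean rounds in every
execution.
\end{definition}

We need a tracker of constant width, which may be slow, and a fast tracker, which may
be wide. In both, it is essential that $H$ does not depend on $\beta$.

\begin{lemma}\label{lem:slow}
For every $\eps$ there is $H$ such that, for every constant $\beta$ and every $N$, there is an
$(H,\eps)$-tracker of constant width that runs in time $2^{2^{O(N)}}$.
\end{lemma}
\noindent The proof is in Appendix~\ref{app:random}.

\begin{lemma}\label{lem:fast}
Let $H=\lceil12/\eps\rceil$ and $\ell=\lceil\log T\rceil$, and suppose $\beta=O(\ell^4)$ and
$N=O(T/\ell^4)$. For all large $T$ there is an $(H,\eps)$-tracker of width $O(\ell^4)$ that
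runs in time $\tO(T)$. Each party can compute its next bit after any partial conversation
in time $\poly(\ell)$, without changing its state.
\end{lemma}
\begin{proof}
Put $R=H^2$. Choose a constant integer $r\ge1500/\eps$ with $r\ell^4\ge R\beta$. For large
$T$ we have $Nr\ell\le2^\ell$, so we may use the family of Theorem~\ref{thm:hash}. Alice packs
every $R$ consecutive entries into one symbol of $\Sigma$. Let $z_t$ be her string of
complete symbols at the start of round $t$. Bob has $H$ pebbles on the tree of strings
over $\Sigma$, initially at the root. The target is $z_t$, which moves at most $N/R$ times.

\emph{The conversation.} In round $t$, Bob sends the depths of his pebbles. For each depth
$j$, Alice says whether $j\le|z_t|$. If so, she sends the value of $h_t$ on her prefix of
length $j$, and the following symbol of $z_t$ if there is one. She may instead declare
that the hash value is \emph{unavailable}, by a rule given below. She also sends the fewer than $R$
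entries not yet packed. Bob's candidates are the positions of his pebbles, each followed
by these entries.

After the round, Bob does nothing if some value was unavailable. Otherwise he
\emph{accepts} each pebble whose position hashes to the value sent for it. If he accepts
none, he pulls at the root. If he accepts some, he takes a deepest one and pulls at its child
labeled by the following symbol, provided that Alice sent one.

\emph{Computing the hash.} Terms of~\eqref{eq:hash} with $2^k\le\ell^2$ are computed
directly. For each larger scale $k$, divide time into periods of $2^k$ rounds. The
\emph{table} for a scale $k$, a period and a string $w$ lists
$P_{k,w}(\alpha_{t,\lambda},Y)$ for all $t$ in the period and all slopes. By multipoint
evaluation it takes time $2^k\poly(\ell)$ to build. Only scales with $2^k\le N$ need tables, and
such a scale has at most $2N/2^k$ periods.

Within one period, the positions $v$ of a given pebble are at distance less than $2^k$
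from each other. So $e_k(|v|)$ takes at most two values. Moreover $v^{(k)}$, which lies at least
$2^k$ steps above $v$, is a prefix of all these positions. Hence Bob needs at most $2H$
tables per scale and period. He builds them as needed while updating his state, in total
time $N\poly(\ell)$.

Alice cannot do the same, because in corrupted rounds she may be handed arbitrary depths.
Instead, she counts the rounds in which each table was needed for the depths handed to
her. When the count reaches $\lceil2^k/\ell^2\rceil$, she builds the table, between rounds.
A hash value is unavailable if it needs a table not yet built. Each round increases at
most $H\ell$ counts, so she too spends time $N\poly(\ell)$. Given the tables, her part of a
conversation takes time $\poly(\ell)$.

\emph{Counting misses.} In clean rounds Alice receives Bob's true depths, so these rounds
need at most $2H$ of her tables per scale and period. The number of clean rounds with an
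unavailable value is therefore at most
\[
\sum_{k:\ \ell^2<2^k\le N}\frac{2N}{2^k}\cdot2H\cdot\frac{2^{k+1}}{\ell^2}\le\frac{8HN}{\ell}.
\]
Next, let $z$ be Alice's final string of symbols. For each vertex $v$ ever occupied with
$|v|\le|z|$, take the difference of $v$ and the prefix of $z$ of the same length. These
differences form a subtree $U$ with $|U|\le N+1$. By Theorem~\ref{thm:hash}, $h_t$ fails on
$U$ in at most $248N/r$ rounds.

In every other clean round, Bob accepts exactly the pebbles that sit on prefixes of $z_t$.
Either $z_t$ is occupied, and the round is not missed, or he makes an aimed pull. By
Lemma~\ref{lem:pebbles} there are at most $(N+H^2N/R)/H=2N/H$ aimed pulls. For large $T$,
each of these three bounds is at most $\eps N/6$.
\end{proof}

\subsection{The Basic Scheme}

Let $b$ be even, and pad $\pi$ to $n=\lceil T/b\rceil$ blocks of $b$ bits. Partial transcripts
made of whole blocks form a $2^b$-ary tree of depth $n$, in which $\gamma$ is a leaf. Take an
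$(H,\eps)$-tracker, and put
\[
K=\lceil16H/\eps\rceil,\qquad N=K^2n,\qquad\beta=HK(b+2).
\]
Alice has $H$ \emph{teams} of $K$ pebbles on this tree, all starting at the root. A log
entry records, for each pebble, whether it stayed, moved up, or moved down along a given
block. Figure~\ref{fig:scheme} describes the scheme.

\begin{figure}[htb]
\begin{framed}\small
In each of the $N$ rounds, the conversation is as follows.
\begin{enumerate}
\item Run the tracker on Alice's log.
\item For each $i\in[H]$, Bob replays the moves of team $i$ in his $i$th candidate,
ignoring impossible moves. Among the pebbles whose resulting positions are consistent with
him, he names a deepest one. If there is none, he says ``none''.
\item For each named pebble, the parties run the next $b$ bits of $\pi$. Alice starts from
its actual position and Bob from its replayed position. A party at a leaf sends zeros.
\end{enumerate}
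After the round Alice reads the string handed to her. For each team, she pulls at the root
if it says ``none''. Otherwise she pulls at the child of the named pebble given by the $b$ bits,
provided that this child exists and is consistent with her. She appends the moves to her log.

\medskip
At the end, Alice outputs every leaf that was occupied at the start of at least
$\eps N/(4H)$ rounds.
\end{framed}
\caption{The basic scheme, which produces Alice's list. A second copy with the roles
exchanged runs in the same rounds and produces Bob's list.}
\label{fig:scheme}
\end{figure}

\begin{proposition}\label{prop:basic}
The scheme of Figure~\ref{fig:scheme} is an $\eps$-list conversation scheme.
\end{proposition}
\begin{proof}
There are $HK$ pebbles, so Alice outputs at most $4H^2K/\eps$ leaves. Suppose at least
$\eps N$ rounds are clean. The tracker misses at most $\eps N/2$ of them. Hence, for some $i$, the
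$i$th candidate is correct in at least $\eps N/(2H)$ clean rounds.

Consider such a round. All of Alice's pebbles sit on strings consistent with her, so
those that are also consistent with Bob are exactly those on prefixes of $\gamma$. Either team
$i$ occupies $\gamma$, or it makes a pull that is aimed at the target $\gamma$. Apply
Lemma~\ref{lem:pebbles}, letting the target first walk $n$ steps from the root to $\gamma$. The
team makes at most $(N+K^2n)/K\le\eps N/(8H)$ aimed pulls. So it occupies $\gamma$ at the
start of at least $3\eps N/(8H)$ rounds, and Alice outputs $\gamma$.
\end{proof}

\begin{corollary}\label{cor:two}
For every $\eps\in(0,1)$ there are:
\begin{enumerate}
\item[(i)] an $\eps$-list exchange scheme with between $T$ and $O(T)$ rounds that runs in time
$2^{2^{O(T)}}$;
\item[(ii)] for large $T$, an $\eps$-list conversation scheme with $N$ rounds of width
$w=O(\log^4T)$, where $T\le Nw=O(T)$. It runs in time $\tO(T)$, and a party can compute its
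next bit after any partial conversation in time $\log^{O(1)}T$ without changing its state.
\end{enumerate}
\end{corollary}
\begin{proof}
For (i), take $b=2$ and the tracker of Lemma~\ref{lem:slow}. The width is constant, so a
party's whole strategy for one conversation is a table of constant size. In each round the
parties exchange these tables, and each plays its own table against the one it received.

For (ii), take $b=2\lceil\log T\rceil^4$ and the tracker of Lemma~\ref{lem:fast}. Only the
cost of Bob's replay needs comment. At each vertex of the tracker's trie he stores the
positions of Alice's pebbles after the entries spelled by that vertex. A position is a
record holding a pointer to its parent, its depth, an oracle handle, and a bit saying whether it is
consistent with him. The data for a new vertex, or for a candidate, come from the data of a stored
vertex by replaying at most $R$ entries. This takes polylogarithmic time.
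\end{proof}

\subsection{Performing the Simulation in Near-Linear Time}

\begin{lemma}\label{lem:recursion}
Suppose that protocols of every length $m$ have $(\eps/2)$-list exchange schemes with between
$m$ and $O(m)$ rounds and time at most $\tau(m)$, where $\tau$ is nondecreasing. Then $T$-bit
protocols have $\eps$-list exchange schemes with between $T$ and $O(T)$ rounds and time
$\tO(T)\cdot\tau(O(\log^4T))$.
\end{lemma}
\begin{proof}
For bounded $T$ use Corollary~\ref{cor:two}(i). Otherwise, let $L$ be the list size of the
given inner schemes, and pad their lists to exactly $L$ entries. Note that $L$ does not
depend on $m$. Run $L^2$ copies, indexed by $(i,j)\in[L]^2$, of the scheme of
Corollary~\ref{cor:two}(ii) with parameter $\eps/(2L^2)$.

In each of the $N$ outer rounds, concatenate the conversations of the copies into one protocol
of length $L^2w$, and run the inner scheme on it. In copy $(i,j)$, hand Alice the relevant
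part of her $i$th list entry, and hand Bob the relevant part of his $j$th. At the end, each
party outputs the union of its $L^2$ lists.

Suppose an $\eps$ fraction of all exchanges is clean. Then in at least $\eps N/2$ outer
rounds, at least an $\eps/2$ fraction of the exchanges is clean. In each such round both inner lists
contain the correct transcript, so the round is clean for some copy. Some copy therefore
has at least $\eps N/(2L^2)$ clean rounds, and its two lists contain $\gamma$.

The number of exchanges is between $Nw$ and $O(Nw)$. Each oracle call of the inner scheme
costs $\log^{O(1)}T$, which gives the time bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Start from Corollary~\ref{cor:two}(i) with parameter $\eps/16$, and apply
Lemma~\ref{lem:recursion} four times. The innermost protocols have length
$m=O((\log\log\log\log T)^4)$, for which $2^{2^{O(m)}}=O(\log T)$. The outermost level
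contributes a factor $\tO(T)$ to the running time, and each other level a factor
$\log^{O(1)}T$.
\end{proof}

\section{Applications -- Simulation with Adversarial Errors}\label{sec:adv}

\begin{theorem}[Main]\label{thm:main}
Fix $q\ge2$ and $0<\eps<\rho_q$. Every two-party protocol of length $T$ has a uniform
deterministic simulation over an alphabet of size $q$ that sends $O(T)$ symbols, runs in time
$T\log^{O(1)}T$, and tolerates a $\rho_q-\eps$ fraction of errors.
\end{theorem}

We run the list scheme a constant number of times, and meanwhile hold a vote on the lists
found so far. Each round is carried over the channel by the following protocol of constant
size. It reports a confidence that is large for a wrong guess only if the adversary
has spent much more than the average budget.

\begin{lemma}\label{lem:exchange}
For every $q\ge2$, $M\ge1$ and $\eta>0$ there is a deterministic protocol over an alphabet
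of size $q$, with fixed length and speaking order, that has the following property. On inputs
$x,y\in[M]$, each party outputs a guess for the other's input and a confidence
$\kappa\in[0,1]$. Define its \emph{score} as $\kappa$ if the guess is right and $-\kappa$
otherwise. If a $\delta$ fraction of the symbols is altered, then both scores are at least
$1-\delta/\rho_q-\eta$.
\end{lemma}
\noindent The proof is in Appendix~\ref{app:exchange}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eta=\eps/2$ and $J=\lceil1/\eta\rceil$. Take the $\eta$-list scheme of
Theorem~\ref{thm:list}, with $N$ rounds and list size $L$. Take the code $C$ of
Lemma~\ref{lem:code}, with length $N$ and $\xi=\eta/(2JL)^2$.

The simulation has $J$ phases, each a fresh run of the list scheme. During a phase, let
$\LL_A$ be the set of strings that Alice output in earlier phases and that are consistent
with her. Define $\LL_B$ similarly. Both sets have size at most $JL$, and
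$\LL_A\cap\LL_B\subseteq\{\gamma\}$.

In round $t$ of a phase, the parties run the protocol of Lemma~\ref{lem:exchange}. Alice's
input is her symbol in the list scheme together with the set
$\{C(u)_t:u\in\LL_A\}$, and Bob's input is analogous. These inputs range over a set of
constant size. Each party treats the first part of its guess as the symbol received in the list scheme.
If $C(u)_t$ lies in the second part of Alice's guess for some $u\in\LL_A$, she gives the
first such $u$ a vote whose weight is her confidence. Bob does likewise. At the end,
each outputs the string with the largest total weight. The communication is $O(JN)=O(T)$,
and the time is $\tO(T)$.

We show that Alice outputs $\gamma$; the argument for Bob is the same. Number all rounds
by $i\in[JN]$. Let $\delta_i$ be the error fraction in round $i$, and put
$s_i=1-\delta_i/\rho_q-\eta$. Since $\rho_q\le\frac14$,
\[
\sum_is_i\ge(\eps/\rho_q-\eta)JN\ge7\eta JN .
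\]
If $s_i>0$ then both guesses are right, so the round is clean for the list scheme. Let
$\mu_i$ be the weight of Alice's vote in round $i$, taken positive for $\gamma$, negative for
another string, and zero if she does not vote. It suffices to prove $\sum_i\mu_i>0$.

Call round $t$ of a phase \emph{colliding} if two members of $\LL_A\cup\LL_B$ have the same
$t$th code symbol. There are at most $\eta JN$ colliding rounds in total, and in each
of them $\mu_i\ge-1\ge s_i-2$.

Call a phase \emph{early} if no previous phase had at least $\eta N$ clean rounds. The early phases
contain at most $\eta JN+N\le2\eta JN$ clean rounds. In all other phases,
$\gamma\in\LL_A\cap\LL_B$.

Now consider a round that is not colliding. If Alice's guess is wrong, then $\mu_i$ is at least her
score, so $\mu_i\ge s_i$. If her guess is right, she can vote only for a member of
$\LL_A\cap\LL_B$, so $\mu_i\ge0$. If in addition the phase is not early, she does vote for $\gamma$,
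and again $\mu_i\ge s_i$. Thus $\mu_i\ge s_i$ unless the phase is early and $s_i>0$. In that
case the round is clean and $\mu_i\ge s_i-1$. Altogether,
\[
\sum_i\mu_i\ge7\eta JN-2\eta JN-2\eta JN>0 .\qedhere
\]
\end{proof}

\section{Applications -- Efficient Simulation with Random Errors}\label{sec:random}

\begin{corollary}\label{cor:bsc}
Fix $p<\frac12$. Every two-party protocol of length $T$ has a deterministic simulation over
the BSC with crossover probability $p$ that sends $O(T)$ bits, runs in worst-case time
$T\log^{O(1)}T$, and fails with probability $2^{-\Omega(T)}$ over the channel errors.
\end{corollary}
\begin{proof}
Take the binary simulation of Theorem~\ref{thm:main} that tolerates a $\frac18$ fraction of
errors. Repeat each bit a constant odd number of times, so that the majority is wrong
with probability at most $\frac1{16}$. These errors are independent, and the simulation
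has at least $T$ bits. By the Chernoff bound, more than $\frac18$ of them are wrong with
probability $2^{-\Omega(T)}$.
\end{proof}

\begin{thebibliography}{GHKRW16}\small
\bibitem[BE14]{BE14} M.~Braverman and K.~Efremenko. List and unique coding for interactive
communication in the presence of adversarial noise. In \emph{FOCS}, 2014.
\bibitem[BK12]{BK12} Z.~Brakerski and Y.~T.~Kalai. Efficient interactive coding against
adversarial noise. In \emph{FOCS}, 2012.
\bibitem[BKS20]{BKS20} Z.~Brakerski, Y.~T.~Kalai, and R.~R.~Saxena. Deterministic and
efficient interactive coding from hard-to-decode tree codes. In \emph{FOCS}, 2020.
\bibitem[BR11]{BR11} M.~Braverman and A.~Rao. Towards coding for maximum errors in
interactive communication. In \emph{STOC}, 2011.
\bibitem[CHS18]{CHS18} G.~Cohen, B.~Haeupler, and L.~J.~Schulman. Explicit binary tree
codes with polylogarithmic size alphabet. In \emph{STOC}, 2018.
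\bibitem[CL91]{CL91} M.~Chrobak and L.~L.~Larmore. An optimal on-line algorithm for $k$
servers on trees. \emph{SIAM J. Comput.}, 20(1), 1991.
\bibitem[DO26]{DO26} S.~Dittmer and R.~Ostrovsky. Explicit $O(1)$ tree code.
arXiv:2611.35200, 2026.
\bibitem[EGH16]{EGH16} K.~Efremenko, R.~Gelles, and B.~Haeupler. Maximal noise in
interactive communication over erasure channels and channels with feedback.
\emph{IEEE Trans. Inform. Theory}, 62(8), 2016.
\bibitem[GG13]{GG13} J.~von zur Gathen and J.~Gerhard. \emph{Modern Computer Algebra}.
Cambridge University Press, third edition, 2013.
\bibitem[GH14]{GH14} M.~Ghaffari and B.~Haeupler. Optimal error rates for interactive
coding II: Efficiency and list decoding. In \emph{FOCS}, 2014.
\bibitem[GHKRW16]{GHKRW16} R.~Gelles, B.~Haeupler, G.~Kol, N.~Ron-Zewi, and A.~Wigderson.
Towards optimal deterministic coding for interactive communication. In \emph{SODA}, 2016.
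\bibitem[GHS14]{GHS14} M.~Ghaffari, B.~Haeupler, and M.~Sudan. Optimal error rates for
interactive coding I: Adaptivity and other settings. In \emph{STOC}, 2014.
\bibitem[GMS11]{GMS11} R.~Gelles, A.~Moitra, and A.~Sahai. Efficient and explicit coding
for interactive communication. In \emph{FOCS}, 2011.
\bibitem[GS11]{GS11} R.~Gelles and A.~Sahai. Potent tree codes and their applications:
Coding for interactive communication, revisited. arXiv:1104.0739, 2011.
\bibitem[GZ22]{GZ22} M.~Gupta and R.~Y.~Zhang. The optimal error resilience of interactive
communication over binary channels. In \emph{STOC}, 2022.
\bibitem[GZ23]{GZ23} M.~Gupta and R.~Y.~Zhang. Efficient interactive coding achieving
optimal error resilience over the binary channel. In \emph{STOC}, 2023. arXiv:2207.01144.
\bibitem[Hae14]{Hae14} B.~Haeupler. Interactive channel capacity revisited. In
\emph{FOCS}, 2014.
\bibitem[MG82]{MG82} J.~Misra and D.~Gries. Finding repeated elements.
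\emph{Sci. Comput. Program.}, 2(2), 1982.
\bibitem[Sch92]{Sch92} L.~J.~Schulman. Communication on noisy channels: A coding theorem
for computation. In \emph{FOCS}, 1992.
\bibitem[Sch96]{Sch96} L.~J.~Schulman. Coding for interactive communication.
\emph{IEEE Trans. Inform. Theory}, 42(6), 1996.
\bibitem[Sho90]{Sho90} V.~Shoup. New algorithms for finding irreducible polynomials over
finite fields. \emph{Math. Comp.}, 54, 1990.
\bibitem[Wan26]{Wan26} H.~Wang. Explicit asymptotically good linear tree codes with
efficient decoding. arXiv:2612.00857, 2026.
\bibitem[Yan25]{Yan25} T.~Yankovitz. CHS-alike $1/O(\log\log n)$-rate tree codes from
elementary binary shifts. Preprint, 2025.
\end{thebibliography}

\appendix
\section*{Appendix}

\section{Random Tree Codes as Trackers}\label{app:random}

\begin{proof}[Proof of Lemma~\ref{lem:slow}]
Put $\theta=\eps/4$ and $H=\lceil2/\theta^2\rceil$. Let $Q$ be a power of two with
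$Q^{\theta/2}\ge2^{2\beta+5}$. Prepend a dummy entry to the log, so that in round $t$ it is a
vertex of depth $t$ in the $2^\beta$-ary tree of depth $N$. We label the non-root vertices
of this tree by elements of $[Q]$. In each round Alice sends the label of her log.

Let $y_1,\dots,y_N$ be the labels Bob receives. A vertex of depth $t$ \emph{matches} if its
label is $y_t$. It is \emph{plausible} if, for every $1\le i\le t$, at least a $\theta$
fraction of the vertices at depths $i,\dots,t$ on its root path match. This depends only on
$y_1,\dots,y_t$. Bob's candidates in round $t$ are the first $H$ plausible vertices of depth
$t$, padded arbitrarily if there are fewer.

We claim that for some labeling, every received sequence has at most $2N/\theta$
plausible vertices in total. Suppose a sequence has more. Form the union of their root
paths, adding one path at a time. Each addition is a final segment of the path to a
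plausible vertex, so at least a $\theta$ fraction of it matches. The union is thus a subtree
with $u>2N/\theta$ non-root vertices, at least $\theta u$ of which match.

Choose the labels independently and uniformly. A subtree with $u$ non-root vertices is
determined by a depth-first walk of $2u$ steps, so there are at most $2^{(2\beta+2)u}$ of them. There
are at most $2^u$ choices for the matching vertices, and $Q^N\le Q^{\theta u/2}$ received
sequences. Given these choices, the required matches occur with probability at most
$Q^{-\theta u}$. The claim therefore fails with probability at most
\[
\sum_{u\ge1}\bigl(2^{2\beta+3}Q^{-\theta/2}\bigr)^u\le\sum_{u\ge1}4^{-u}<1 .
\]
Both parties find the first labeling that satisfies the claim by exhaustive search, in time
$2^{2^{O(N)}}$.

By the claim, at most $(2N/\theta)/H\le\theta N$ rounds have more than $H$ plausible
vertices. It remains to count the clean rounds in which the log is not plausible. Take the
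last round $t$ in which it is not plausible, and an interval $[i,t]$ that shows this. The log
matches in every clean round, so less than a $\theta$ fraction of $[i,t]$ is clean.
Repeat with the rounds before $i$. The resulting intervals are disjoint and cover all
rounds in which the log is not plausible, so at most $\theta N$ such rounds are clean. The
tracker misses at most $2\theta N=\eps N/2$ clean rounds.
\end{proof}

\section{Details of Lemma~\ref{lem:exchange}}\label{app:exchange}

The protocol follows the question-and-answer design of~\cite{GZ22,GZ23}. Where their
parties update or answer with some probability, ours move by a fractional amount or
answer in a fraction of the next message. Write $\rho=\rho_q$.

\paragraph{The code.}
We define words $c(z,\sigma)$ for $z\in[M]^2$ and $\sigma\in\{-1,0,1\}$. For $q\ge3$, the
coordinates are the functions $F:[M]^2\to\mathbb Z_q$, and the symbol at $F$ is
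$F(z)+\sigma$. For $q=2$, the coordinates are the pairs $(F,i)$ with $i\in\{-1,0,1\}$, and the
symbol at $(F,i)$ is $F(z)+\mathbf 1[i=\sigma]$.

Words with different $z$ have relative distance $1-1/q\ge3\rho$. Distinct words with the
same $z$ have relative distance $\frac23$ if $q=2$ and $1$ otherwise, which is at least
$4\rho$. Let $D$ be relative Hamming distance divided by $2\rho$. In this metric the two
distances are at least $\frac32$ and $2$, respectively.

\paragraph{The protocol.}
Consider a continuous path through vertices $1,\dots,M$, with edges of length $4$ and an
infinite ray attached at each vertex. Each party has a marker on this tree, starting at
vertex $1$. Its guess is the vertex nearest to its marker, the smaller one in case of a tie.
To \emph{move towards $g$} is to move in the direction of the infinite end of ray $g$. Let
$\hat y$ be Alice's guess and $\hat x$ be Bob's. Their \emph{pairs} are $z_A=(x,\hat y)$ and
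$z_B=(\hat x,y)$, and their \emph{questions} are $c(z_A,0)$ and $c(z_B,0)$.

The parties alternate, sending $2n$ messages of $W$ slots each, with one word per slot. Here
$W=\lceil4/\eta\rceil$ and $n=\lceil(16M+12)/\eta\rceil$. The first message has Alice's
question in every slot.

While Bob processes a message, he holds $\hat x$ fixed. He uses the following
\emph{centers} $c$, each with a \emph{height} $h_c$. For the word $w$ received in each slot, he
computes $a_c(w)=\max(h_c-D(w,c),0)$ for every center and acts as indicated.
\begin{enumerate}
\item[(a)] The centers $c(z_B,\sigma)$ have height $1$. He moves $a_c(w)/W$ towards
$\hat x+\sigma$, if this vertex exists.
\item[(b)] The centers $c((x',y),0)$ with $x'\ne\hat x$ have height $\frac12$. He moves
$a_c(w)/W$ towards $x'$.
\item[(c)] The centers $c((x',y'),0)$ with $y'\ne y$ have height $\frac12$. He adds $2a_c(w)$
to the \emph{credit} of $(x',y')$. Credits start at zero for each message.
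\end{enumerate}
He then updates his guess and replies. For each $z=(x',y')$ with credit $f$, he fills
$\lfloor f\rfloor$ slots with the \emph{answer} $c(z,\sign(y-y'))$. He fills the remaining slots with
his question. Alice acts symmetrically, with the two coordinates exchanged.

Distinct centers satisfy $D(c,c')\ge h_c+h_{c'}$, so at most one $a_c(w)$ is positive.
Hence the answers fit in the reply, and a marker moves at most $1$ per message. At the end,
a party's confidence is the distance of its marker from the path, divided by $n$.

\paragraph{Analysis.}
Let $\psi_A$ be the distance of Alice's marker from vertex $y$, taken positive on ray $y$
and negative elsewhere. Define $\psi_B$ likewise with $x$. Both start in $[-4M,0]$. A party with a
wrong guess has $\psi\le0$, and a party's final score is at least $\psi/n$.

Let $D_i$ be the average over the slots of message $i$ of the distance $D$ between the
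sent and received words. Then $\sum_iD_i=n\delta/\rho$. Let $g_i$ be the change in the
receiver's $\psi$ caused by message $i$. Let $u_i$ be the fraction of slots of message $i$ that
answer the receiver's current pair, and let $v_i$ be the fraction that answer other pairs. Put
$p_i=(u_i-v_i)/2$, so that $p_1=0$ and $|p_i|\le\frac12$. We define $p_{2n+1}$ from the reply that
would be sent next.

Suppose Bob receives message $i$; the other case is symmetric. Give the sign $s_c=+1$ to each
center that equals $c(z_B,\sign(x-\hat x))$, $c((x,y),0)$ or Alice's question. Give the sign $-1$
to all other centers, and put $V(w)=\sum_cs_ca_c(w)$. The function $V$ is $1$-Lipschitz in $D$.
Indeed, each $a_c$ is $1$-Lipschitz, and if $a_c(w)>0$ and $a_{c'}(w')>0$ with $c\ne c'$, then
\[
|V(w)-V(w')|\le h_c+h_{c'}-D(w,c)-D(w',c')\le D(w,w').
\]
The same holds for the sum over any subset of the centers.

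A move caused by a center of sign $+1$ raises $\psi_B$ by its full length. This is clear for
a move towards $x$. For a move towards $\hat x+\sigma$ with $\sigma=\sign(x-\hat x)\ne0$, the marker
starts the message at distance at least $2$ from that vertex and does not reach it. So it also moves
towards $x$. Any other move lowers $\psi_B$ by at most its length.

Alice's pair does not change before she receives the reply. So the credit of a type~(c) center
counts towards $u_{i+1}$ if its sign is $+1$, and towards $v_{i+1}$ otherwise. Rounding down costs at
most one slot of $u_{i+1}$. Let $\overline V_i$ be the average of $V$ over the words
\emph{sent} in message $i$. By the Lipschitz property,
\begin{equation}\label{eq:step}
g_i+p_{i+1}\ge\overline V_i-D_i-1/W .
\end{equation}
An answer to the receiver's pair has $V=1$. Any other answer is at distance at least
$\frac32$ from all centers and has $V=0$. The sender's question has $V=1$ if both guesses are
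right, and $V=\frac12$ otherwise. Hence $\overline V_i\ge\frac12+p_i$, and for every message
\begin{equation}\label{eq:sum}
g_i+p_{i+1}-p_i\ge\tfrac12-D_i-1/W .
\end{equation}
This bounds the joint progress of the two parties. The next lemma bounds Alice's own progress
while Bob is right.

\begin{lemma}\label{lem:right}
Suppose Alice sends message $i$, and Bob's guess is right both before and after he
processes it. Then
\[
g_{i+1}+p_{i+2}-p_i\ge1-D_i-D_{i+1}-2/W .
\]
\end{lemma}
\begin{proof}
Alice never answers the pair $(x,y)$, so $u_i=0$ and $p_i=-v_i/2\le0$.

Suppose her guess is wrong. Restrict $V$ to the centers of type~(c). The restricted sum is
$\frac12$ on her question and $0$ on her answers, so its average on the words sent is
$\frac12+p_i$. As in~\eqref{eq:step}, $p_{i+1}\ge\frac12+p_i-D_i-1/W$. Adding~\eqref{eq:sum} for
message $i+1$ gives the claim.

Suppose her guess is right. Then every word she sends is at distance at least $\frac32$ from
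every center of type~(c). A slot thus earns credit only if it is corrupted by more than $1$ in
the metric $D$, and it earns at most $1$. So $v_{i+1}\le D_i$. Also $u_{i+1}=0$, since Bob never
answers $(x,y)$. All other slots of his reply hold $c((x,y),0)$, on which Alice's function $V$ is
$1$. Hence $\overline V_{i+1}\ge1-D_i$, and the claim follows from~\eqref{eq:step} for message
$i+1$ and $p_i\le0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exchange}]
Let $m\le2n$ be the largest number such that Bob's guess is wrong after $m$ messages, or
$m=0$ if there is none. At that moment $\psi_B\le0$. Summing~\eqref{eq:sum} over $i\le m$ shows
that at the same moment
\[
\psi_A\ge\sum_{i\le m}\bigl(\tfrac12-D_i-1/W\bigr)-8M-\tfrac12 .
\]
Group the later messages into consecutive pairs $(i,i+1)$, where Alice sends message $i$ and
$i\ge m+2$. Lemma~\ref{lem:right} applies to each pair. Its terms $p_{i+2}-p_i$ telescope to at
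most $1$. At most three messages are left over. Each lowers $\psi_A$ by at most $1$, and has
$\frac12-D_i-1/W\le\frac12$. So at the end
\[
\psi_A\ge\sum_{i=1}^{2n}\bigl(\tfrac12-D_i-1/W\bigr)-8M-6
=n\Bigl(1-\frac\delta\rho-\frac2W\Bigr)-8M-6\ge n\Bigl(1-\frac\delta\rho-\eta\Bigr).
\]
The argument did not use who speaks first, so the same bound holds for $\psi_B$. Dividing by
$n$ gives the bound on both scores.
\end{proof}

\end{document}
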